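\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,fullpage,parskip}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\renewcommand{\Re}{\mathrm{Re}}
\renewcommand{\Im}{\mathrm{Im}}
\renewcommand{\H}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\B}{\mathsf B}
\newcommand{\n}{\mathbf n}
\newcommand{\dd}{\mathfrak d}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dv}{div}

\title{Concentration compactness for energy-critical Schr\"odinger maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

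\begin{document}

\begin{abstract}
We show that a Schr\"odinger map from $\R^{2+1}$ into $\H^2$, of any energy, can be continued as long as it stays uniformly continuous, and that it scatters if its mean oscillation stays small. For the target $\Sp^2$ the same holds below the mass of the Townes soliton, which is sharp for scattering. We then prove the large data conjecture for $\H^2$ for all data invariant under one rotation of sufficiently high order. Without symmetry, we reduce the conjecture to the exclusion of a compact travelling solution. That exclusion is left open.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be the sphere $\Sp^2$ or the hyperbolic plane $\H^2$, with curvature $\mu=+1$ or $\mu=-1$. In the usual models $M\subset\R^3$, a Schr\"odinger map on $\R^{2+1}$ solves
\begin{equation}\label{SM}
\partial_t\phi=\phi\times_\mu\Delta\phi=\partial_l(\phi\times_\mu\partial_l\phi),
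\end{equation}
where $\times_\mu$ is the Euclidean or Minkowski cross product. The second form also defines weak solutions. The scaling $\phi(t,x)\mapsto\phi(\lambda^2t,\lambda x)$ preserves \eqref{SM} and the conserved energy $E(\phi)=\frac12\int|\nabla\phi|^2dx$, so the problem is energy critical. We call a solution \emph{smooth} if $\phi-Q\in C_tH^\infty_x$ for some $Q\in M$.

\begin{thm}[Local theory \cite{SSB,DW,Mc}]\label{local}
Smooth data launch a unique maximal smooth solution. It extends past a finite time $T$ if $\nabla\phi\in L^2_tL^\infty_x$ up to time $T$.
\end{thm}

The second assertion is the usual covariant energy estimate. We say that a global solution \emph{scatters} if $\nabla\phi\in L^4(\R\times\R^2)$. By Proposition \ref{apriori} below, the dyadic pieces of $\nabla\phi$ in the caloric gauge are then asymptotic to free waves.

The large data conjecture, stated in \cite{BIKT16}, is that every solution with target $\H^2$ is global and scatters. Small energy is treated in \cite{BIKT11}, and data small in $\dot B^1_{2,\infty}$ in \cite{Sm13,Do17}. The large data results of \cite{GK,BIKT13,BIKT16} assume radial or equivariant symmetry, which leaves one space variable. For general data, Dodson and Smith \cite{DS} proved that a solution continues while its $\ell^2L^4_{t,x}$ norm is finite; see also \cite{CH1}. On the sphere, scattering can fail below $4\pi$. Let $W$ be the positive radial $H^1$ solution of $\Delta W-W+W^3=0$. Chung and Han \cite{CH2} and Wei \cite{Wei} constructed solitary waves whose amplitude tends to zero and whose energy tends to $\|W\|_{L^2}^2<4\pi$. Accordingly we set
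\[
E_*=\infty\ \text{ for }\H^2,\qquad E_*=\|W\|_{L^2}^2\ \text{ for }\Sp^2 .
\]

Our first result replaces the space-time controlling norm by a fixed-time quantity that involves no derivative. For a disc $B$ put $\osc(\phi,B)=\inf_{Q\in M}|B|^{-1}\int_Bd(\phi,Q)\,dx$.

\begin{thm}[Oscillation controls the flow]\label{thmA}
For each $E<E_*$ there are $\eps_0,C>0$ with the following property. Let $\phi$ be a smooth solution on a compact interval $I$ with $E(\phi)\le E$. If $\osc(\phi(t),B)\le\eps_0$ for all $t\in I$ and all discs of radius at most $|I|^{1/2}$, then $\|\nabla\phi\|_{L^4(I\times\R^2)}\le C$.
\end{thm}

The solitary waves just mentioned show that this fails on the sphere for every $E>E_*$.

For the target $\H^2$, let $(r,\theta)$ be polar coordinates about $Q$. The mass $\mathsf M=\int(\cosh r-1)\,dx$ and the momentum $\mathsf P=\int(\cosh r-1)\nabla\theta\,dx$ are conserved.

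\begin{cor}\label{corB}
\emph{(a)} A smooth solution on $[0,T)$, $T<\infty$, with energy below $E_*$ extends past $T$ if the maps $\phi(t)$ have a common modulus of continuity.

\emph{(b)} For each $E$ there is $\sigma>0$ such that all smooth nonconstant data into $\H^2$ with $E(\phi_0)\le E$ and $E(\phi_0)-|\mathsf P|^2/\mathsf M\le\sigma$ give global scattering solutions.
\end{cor}

Part (b) applies to $\exp_Q(|\xi|^{-1}e^{ix\cdot\xi}u)$ for any Schwartz function $u$, of any size, once $|\xi|$ is large.

Call $\phi$ \emph{$m$-symmetric} if $\phi(t,e^{2\pi i/m}x)=\iota\,\phi(t,x)$ for some orientation-preserving isometry $\iota$ of the target. For $m=1$ this is no restriction.

\begin{thm}[Main result]\label{thmC}
Let $M=\H^2$. There is an absolute constant $\cE\in(0,\infty]$ such that the following hold.

\emph{(a)} If $m\ge1$ and $E<m\cE$, then every smooth $m$-symmetric solution with energy at most $E$ is global, and $\|\nabla\phi\|_{L^4(\R\times\R^2)}\le C(E,m)$.

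\emph{(b)} If $\cE<\infty$, there is a global weak solution of constant energy $\cE$ whose gradient is in $L^4_{t,x}$ on bounded time intervals and on no half-line. For suitable $\lambda(t)$ and $x(t)$, the maps $\phi(t,x(t)+\lambda(t)\,\cdot)$ are precompact modulo isometries, in the sense of $L^2_{loc}$ convergence together with convergence of the energy. This solution travels: there are intervals $J_n$ with $\sup_{J_n}\lambda=o(|J_n|^{1/2})$, and along any such sequence $|J_n|^{-1/2}\operatorname{diam}x(J_n)\to\infty$.
\end{thm}

Thus at each energy the conjecture holds for all data with a large enough finite symmetry group, a class in which the problem remains two-dimensional. Equivariant maps are $m$-symmetric for every $m$. We do not prove that $\cE=\infty$, so the unrestricted conjecture remains open.

Theorem \ref{thmA} is modelled on the energy dispersion theorem of Sterbenz and Tataru \cite{ST} for wave maps. Theorem \ref{thmC} follows the scheme of Kenig and Merle \cite{KM}, which Krieger and Schlag \cite{KS} carried out for wave maps. The use of virial identities \cite{PV} to obtain bilinear estimates in the caloric gauge is due to Smith and Dodson \cite{Sm13,Do12,DS}.

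Two difficulties are specific to large data. First, a solution of small amplitude can concentrate as a modulated plane wave. Such waves obey the cubic NLS, as in \cite{CH2,Wei}, and we control them with Dodson's theorems \cite{Do15,Do16}. Killip, Stovall and Visan \cite{KSV} use NLS in the same way for the Klein--Gordon equation. Second, low frequencies shift the phase of high frequencies by an amount that is not small, so they could refocus a wave that has already scattered. We show that they cannot do so indefinitely. No stability theory for \eqref{SM} is needed.

\section{The caloric gauge}

We use the gauge of \cite{Tao,BIKT11,Sm12}. Let $\phi(s,t,x)$ solve the harmonic map heat flow in $s>0$ for each $t$. In an oriented orthonormal frame, the derivatives $\partial_\alpha\phi$ become complex scalars $\psi_\alpha$, the connection becomes $D_\alpha=\partial_\alpha+iA_\alpha$, and
\[
D_\alpha\psi_\beta=D_\beta\psi_\alpha,\qquad F_{\alpha\beta}:=\partial_\alpha A_\beta-\partial_\beta A_\alpha=\mu\Im(\bar\psi_\beta\psi_\alpha).
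\]
Without an index, $\psi$, $A$ and $D$ denote the spatial components. Put
\[
v=\psi_s=D_l\psi_l,\qquad w=\psi_t-iv,\qquad\Theta=\psi_l\psi_l,\qquad\cL u=D^2u+\tfrac\mu2(|\psi|^2u-\Theta\bar u).
\]
Thus $w$ measures the failure of $\phi(s)$ to solve \eqref{SM}. When $A_s=0$, commuting derivatives gives
\begin{gather}
\partial_s\psi_l=D_lv=\cL\psi_l,\qquad\partial_sv=\cL v,\qquad\partial_sw=\cL w+i\mu\Theta\bar v,\label{heat}\\
\cP_sv=\cM:=\tfrac{i\mu}2(|\psi|^2v+\Theta\bar v)+\cL w,\qquad\cP_s:=D_t-iD^2\ \text{ at heat time }s.\label{schr}
\end{gather}

Fix $E_0<E_*$. Implicit constants may depend on $E_0$. A \emph{caloric family} on a time interval is a heat flow as above, locally Lipschitz in $t$, such that for each $t$
\begin{equation}\label{family}
\sup_sE(\phi(s,t))\le E_0,\qquad\int_0^\infty\|\psi\|_{L^\infty_x}^2\,ds\le C_0,\qquad\sup_s\|w\|_{L^1_x}\le C_1 .
\end{equation}
Here $C_0$ and $C_1$ are large constants depending on $E_0$. By the diamagnetic inequality, a solution of $\partial_su=\cL u+G$ satisfies
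\begin{equation}\label{dia}
|u(s)|\lesssim e^{(s-s')\Delta}|u(s')|+\int_{s'}^se^{(s-s'')\Delta}|G(s'')|\,ds''.
\end{equation}
On $\H^2$ the curvature term has a good sign, and \eqref{dia} holds with constant $1$. In particular $E(\phi(s))=\int_s^\infty\|v\|^2_{L^2_x}ds'$.

The heat flow of a smooth solution of energy at most $E_0$ is a caloric family. On $\H^2$, the second bound in \eqref{family} follows from \eqref{dia}. On $\Sp^2$, it is Smith's theorem \cite[Corollary 7.5]{Sm12}, valid for $E_0<4\pi$. The third bound follows from \eqref{dia}, because $w(0)=0$ and $\int\||\psi|^2v\|_{L^1_x}ds\lesssim1$.

Parabolic regularity gives $|D^\nu\psi|\lesssim s^{-(\nu+1)/2}$ and $|D^\nu w|\lesssim s^{-1-\nu/2}$. In a frame with $A_s=0$, the connection $A_\alpha+\int_s^\infty F_{s\alpha}\,ds'$ is independent of $s$ and flat. Removing it gives the caloric gauge,
\begin{equation}\label{A}
A_\alpha(s)=\mu\int_s^\infty\Im(\bar v\psi_\alpha)\,ds'.
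\end{equation}
In this gauge $\|\partial^\nu\psi\|_{L^p_x}+\|\partial^\nu A\|_{L^p_x}\lesssim s^{1/p-(\nu+1)/2}$ for $p>2$, and $|A_t|\lesssim s^{-1}$. By Arzel\`a--Ascoli, caloric families and their gauge fields are precompact, locally uniformly, modulo isometries and constant phases.

Our substitute for Littlewood--Paley pieces is $v_k=2^{-k}v(4^{-k})$. Let
\[
\omega_k=4^k\langle2^kx\rangle^{-10},\qquad v_k^*=\omega_k*|v_{k+1}|,\qquad\psi_k^*=\omega_k*|\psi(4^{-k-1})|.
\]
For $4^{-k}\le s\le4^{1-k}$, interior parabolic regularity, \eqref{dia} and $\psi(s)=-\int_s^\infty Dv\,ds'$ give
\begin{equation}\label{dom}
|\partial^\nu v|\lesssim2^{(\nu+1)k}v_k^*,\qquad|\partial^\nu\psi|\lesssim2^{\nu k}\psi_k^*,\qquad|\partial^\nu\psi|\lesssim\sum_{j\le k}2^{\nu j}v_j^*.
\end{equation}
The starred functions obey Bernstein's inequalities at frequency $2^k$.

From now on $\|\cdot\|_p$ is a space-time norm, and $\cS=L^\infty_tL^2_x\cap L^4_{t,x}$. An \emph{approximate solution} on a compact interval $I$ is a caloric family together with a \emph{level} $k_0$. With $s_0=4^{-k_0}$, its \emph{energy} is $\sup_tE(\phi(s_0,t))$, and its \emph{size} and \emph{defect} are
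\[
S(I)=\|\psi(s_0)\|_4,\qquad\dd=\|v_{k_0}\|_\cS+2^{k_0}\|w(s_0)\|_{4/3}.
\]
A caloric family is an \emph{exact solution} if, on compact intervals, $S$ stays bounded and $\dd\to0$ as $k_0\to\infty$. Its size and energy are the upper limits of those of its levels. Its energy is constant in time, since $\partial_tE(\phi(s))=-\Re\int\bar vw\,dx$. Smooth solutions are exact.

For $\H^2$ we need two more remarks. First, $\|d(\phi(s),\phi(s'))\|_{L^2_x}^2\le E_0|s-s'|$, so a caloric family has a trace $\phi(0)$. The distance between two heat flows is subcaloric. Applying this to translates gives $|\psi_l(s)|\le e^{s\Delta}|\partial_l\phi(0)|$. Hence the energy and size of an exact solution are those of its trace. Moreover $\psi(s)\to\psi(0)$ in $L^2_x$ in any smooth frame of $\H^2$, and the trace is a weak solution of \eqref{SM}. Second, an exact solution satisfies \eqref{family} with constants determined by its own energy, by \eqref{dia}.

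\section{Function spaces}

Let $\cN=L^1_tL^2_x+L^{4/3}_{t,x}$ and $\cV=L^2_{t,x}+L^1_tL^\infty_x$, so that $\cV\cdot\cS\subset\cN$. We write $U^2$ and $V^2$ for the spaces adapted to $e^{it\Delta}$, and use two facts from \cite[\S2]{HHK}.

First, $U^2\subset V^2\subset L^q_tL^r_x$ when $\frac1q+\frac1r=\frac12$ and $q>2$, and
\[
\|u\|_{V^2}\lesssim\|u(t_0)\|_{L^2}+\sup_{\|\varphi\|_{U^2}\le1}\Big|\iint(\partial_t-i\Delta)u\,\bar\varphi\Big|.
\]
Second, if $\|u\|_{V^2}\le1$ and $0<\sigma<1$, then $u$ has a \emph{step approximation}. This consists of $O(\sigma^{-2})$ free waves on disjoint intervals, each agreeing with $u$ at one time. The error is $O(\sigma)$ in $L^\infty_tL^2_x$ and $O(\sigma^{1/2})$ in $L^4$. Also $\|u\|_4^2\lesssim\|u\|_{V^2}\|u\|_{L^\infty L^2}$.

A \emph{frame} $g=(\tau,y,\lambda,\xi)$ acts on functions, extended by zero in time, by
\[
u^g(t,x)=\lambda e^{-i\lambda x\cdot\xi-i\lambda^2t|\xi|^2}u(\tau+\lambda^2t,\,y+2\lambda^2t\xi+\lambda x).
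\]

\begin{lem}\label{inverse}
For all $C,\sigma>0$ there is $\eta>0$ with the following property. If $\|u_n\|_{V^2}\le C$ and $\|u_n\|_4\ge\sigma$, then along a subsequence $u_n^{g_n}\rightharpoonup u$ for some frames $g_n$, with $\|u\|_4\ge\eta$.
\end{lem}

\begin{proof}
By a diagonal argument it suffices to show that $\|u_n\|_4\to0$ if all such weak limits vanish. Replace one factor in $\iint|u_n|^4$ by a step approximation. It is then enough to show that $\iint|u_n|^3|e^{it\Delta}f_n|\to0$ for $f_n$ bounded in $L^2$.

By the linear profile decomposition \cite{MV}, $e^{it\Delta}f_n$ is, up to a small error in $L^4$, a finite sum of fixed compactly supported functions placed in frames $g_n$. So we need $u_n^{g_n}\to0$ in $L^3_{loc}$. Bounded sets of $V^2$ are precompact in $L^3_{loc}$, by step approximation, local smoothing and the $L^4$ bound.
\end{proof}

Our bilinear norm is $\B(f,g)=\sup_y\|f(t,x+y)g(t,x)\|_2$. It increases by at most $\|\omega\|_{L^1}$ when a factor is convolved with a spatial kernel $\omega$. Suppose $(D_t-iD^2)u=G$ for some real connection, and set
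\[
\n_k(u)^2=\big\||u|+2^{-k}|Du|\big\|_{L^\infty L^2}^2+\iint|G|\big(|u|+2^{-k}|Du|\big)+2^{-k}\iint\big(|F_{tl}||u|^2+|F_{12}||u||Du|\big).
\]

\begin{lem}\label{virial}
Let $u,u'$ be two such functions, possibly with different connections. For $j\le k$,
\[
\B(\omega_j*|u'|,Du)\lesssim2^{(j+k)/2}\n_j(u')\n_k(u)+\big(2^j\|u'\|_4+\|Du'\|_4\big)\|u\|_4 .
\]
\end{lem}

\begin{proof}
Put $\rho=|u|^2$ and $p=\Im(\bar uDu)$, and likewise for $u'$. Then $\partial_t\rho+2\dv p=2\Re(\bar uG)$ and
\[
\partial_tp_l+2\partial_m\Re(\overline{D_lu}D_mu)-\tfrac12\partial_l\Delta\rho=2\Im(\bar GD_lu)+\partial_l\Im(\bar uG)+O(|F_{tl}|\rho+|F_{12}||p|).
\]
Let $a(x)=(|x|^2+4^{-j})^{1/2}$, and differentiate $\iint\nabla a(x-y)\cdot(p(x)\rho'(y)-\rho(x)p'(y))\,dx\,dy$ in time. With $Z=Du(x)u'(y)-u(x)Du'(y)$, the derivative is
\[
2\iint\partial_{lm}a\,\Re(\bar Z_lZ_m)+O\Big(\iint|\Delta^2a|\,\rho\rho'\Big)
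\]
plus source terms. Since $|\nabla a|\le1$ and $|\nabla^2a|\lesssim2^j$, the functional and the time integral of the source terms are $O(2^k\n_j(u')^2\n_k(u)^2)$. We have $\|\Delta^2a\|_{L^1}\lesssim2^j$ and $\nabla^2a\ge0$, with $\nabla^2a\gtrsim2^j$ on $|x|\le2^{-j}$. This gives the claim with $\omega_j$ replaced by the normalized indicator of that disc. Translate $u'$ and sum.
\end{proof}

\begin{thm}[Dodson \cite{Do15,Do16}]\label{NLS}
For $E<E_*$ there are $\Lambda,\sigma>0$ with the following property. Suppose $u\in L^4(J\times\R^2)$ solves $(\partial_t-i\Delta)u=i\mu|u|^2u+G$, with $\sup_t\|u\|_{L^2}^2\le E$ and $|\iint G\bar\varphi|\le\sigma\|\varphi\|_{U^2}$ for all $\varphi$. Then $\|u\|_4\le\Lambda$.
\end{thm}

Dodson's theorems are the case $G=0$, with some bound $\Lambda_0$. In general, work on an initial subinterval where $\|u\|_4\le\Lambda_0+1$, and subtract the Duhamel integral of $G$, which is $O(\sigma)$ in $L^4$. The result solves NLS with a small error in $L^{4/3}$. The stability lemma of \cite{TVZ} then improves the bound on $\|u\|_4$, and continuity finishes the proof.

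\section{The main result}

In this section we state the main technical theorem and reduce it to three propositions. We work in one of three classes of approximate solutions:
\begin{itemize}
\item the \emph{full} class;
\item the \emph{symmetric} class, in which $M=\H^2$ and the family is $m$-symmetric for a fixed $m\ge2$;
\item the \emph{dispersed} class, in which $\|v(s)\|_\infty\le\delta\max(s^{-1},|I|^{-1})$ for all $s$, with $\delta$ as in \eqref{L}.
\end{itemize}
Each class is preserved by lowering the level and by shrinking $I$. Within a class, define
\begin{equation}\label{L}
L(E)=\lim_{\delta\to0}\ \sup\{S(I):\ \dd\le\delta,\ \text{energy}\le E+\delta\}.
\end{equation}
If $L(E_0)=\infty$, put $E_c=\inf\{E:L(E)=\infty\}$. Then $L(E_c)=\infty$ as well. Let $\cE$ be the supremum of those $E$ for which the exact solutions into $\H^2$ of energy at most $E$ have uniformly bounded size.

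Given $t_0$, define the frequency envelope
\[
\beta_k=\eps^{-2}\dd\,2^{(k-k_0)/10}+\sup_{j\le k_0}2^{-|j-k|/10}\|v_j(t_0)\|_{L^2},\qquad k\le k_0 .
\]
It satisfies $\|\beta\|_{\ell^2}^2\lesssim E(\phi(s_0,t_0))+\eps^{-4}\dd^2$.

\begin{prop}\label{apriori}
There is $\eps=\eps(E_0)>0$ such that the following holds if $S(J)\le\eps$, $\dd\le\eps^3$ and $t_0\in J$. For $j\le k\le k_0-20$ and $s\sim4^{-k}$,
\begin{gather}
2^{-k}\|v(s)\|_{V^2}+2^k\|w(s)\|_{4/3}\lesssim\beta_k,\qquad\|P_{\le j}v_k\|_4\lesssim2^{(j-k)/2}\beta_k,\label{ap1}\\
S(J)^4\lesssim\|\beta\|_{\ell^2}^3\sup_{k\le k_0}\|v_k\|_4+\dd^4 .\label{ap2}
\end{gather}
\end{prop}

By continuity in $J$, this shows that $L(E)<\infty$ for small $E$. Hence $E_c>0$ and $\cE>0$. We call $J$ a \emph{unit interval} if $\eps/2\le S(J)\le\eps$.

\begin{thm}[Main technical result]\label{tech}
In the dispersed class, $L(E_0)<\infty$.

Suppose that $L(E_0)=\infty$ in the full class, or in the symmetric class with $E_0<m\cE$. Let $\phi_n$ be approximate solutions in that class, with $\dd\to0$ and energy at most $E_c+o(1)$. Suppose they are defined on consecutive unit intervals $J_{i,n}$, $|i|\le n$, and that $J_{0,n}$ ends at $t=0$.

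Then, after scalings, spatial translations and isometries, a subsequence converges to an exact solution of energy $E_c$. Each $J_{i,n}$ converges to a bounded nondegenerate interval on which the limit has size $\gtrsim1$. In the symmetric class no translations are needed.
\end{thm}

Consider such a sequence in any of the three classes; in the dispersed class we also take $\delta\to0$. We pass to subsequences freely. By \eqref{ap2}, each $J_{i,n}$ has a frequency $k=k_{i,n}$ with $\|v_k\|_4\gtrsim1$ there. Since $\dd\to0$, \eqref{dia} forces $k_0-k\to\infty$. Lemma \ref{inverse} gives frames in which $v_k1_{J_{i,n}}$ has a weak limit of $L^4$ norm at least $\eta=\eta(E_0)$. We call this the \emph{bubble} of the $i$th interval.

Rescale so that $k=0$. Then $v_0$ is bounded in $H^1_x$, and its low frequencies are small by \eqref{ap1}. So only two cases occur.
\begin{itemize}
\item \emph{Type I}: $\lambda_n\sim1$ and $\xi_n$ is bounded. We may take $\lambda_n=1$, $\xi_n=0$ and $\tau_n\in J_{i,n}$. The translated families converge to a \emph{profile}. By \eqref{ap1} and Fatou's lemma it is an exact solution. Its energy is $\gtrsim\eta^4$, and its size on $\lim J_{i,n}$ is $\gtrsim\eta$.
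\item \emph{Type II}: $\lambda_n\to\infty$ and $\xi_n\to\xi\ne0$.
\end{itemize}
Two type I bubbles are \emph{equivalent} if their scales are comparable and their centers stay a bounded parabolic distance apart at that scale. Two type II bubbles are equivalent if they have the same $k_{i,n}$ and the same $\xi$.

\begin{prop}\label{typeI}
The energies of the profiles of pairwise inequivalent type I bubbles have sum at most $E_c$.
\end{prop}

\begin{prop}\label{typeII}
A type II class contains the bubbles of only finitely many intervals. Moreover, at every time in $\bigcup_{|i|\le N}J_{i,n}$, with $N$ fixed, $v(s)$ has mass $\gtrsim\eta^4$ in $L^2(ds\,dx)$ in a shrinking ball of frequencies about $\xi$. The same is true of $v_0$ in $L^2(dx)$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{tech}]
There are finitely many type I classes, by Proposition \ref{typeI}. There are finitely many type II classes, by Proposition \ref{typeII} and the bound $\sum_k\|v_k(0)\|_{L^2}^2\lesssim1$. Hence some type I class contains the bubbles of infinitely many intervals.

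In the dispersed class there are no type I bubbles. Indeed, such a bubble requires $\liminf|I_n|>0$ at its own scale, and then $\|v_0\|_\infty\to0$. This contradiction proves the first assertion.

In the other classes we obtain a profile of infinite size. In the symmetric class, suppose that $|y_n|\to\infty$. Rotating the frame gives $m$ inequivalent profiles of equal energy. That energy is at most $E_0/m<\cE$, which is impossible. So we may take $y_n=0$, and the profile is $m$-symmetric.

In either class the profile has energy at least $E_c$, by the definition of $E_c$. Proposition \ref{typeI} shows that its energy is exactly $E_c$ and that there is no other type I class. At the time $\tau_n$, the functions $v(s)1_{s\ge s_0}$ then converge strongly in $L^2(ds\,dx)$ in the frame of the profile. By Proposition \ref{typeII}, there is no type II class. So all the bubbles belong to one class. In particular every rescaled $J_{i,n}$ meets a bounded set and has length bounded below, and the remaining assertions follow.
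\end{proof}

\section{Bounds along the heat flow}\label{sec:bounds}

We prove Proposition \ref{apriori}. Define $a_k$ in the same way as $\beta_k$, with $\|v_j\|_4$ in place of $\|v_j(t_0)\|_{L^2}$. By \eqref{dia} and \eqref{dom}, $\|\psi(s)\|_4\lesssim\eps$ for $s\ge s_0$, and $a_k\lesssim\eps$.

For $k$ within a bounded distance of $k_0$ we have $\|v_k\|_\cS\lesssim\dd$ and $\|\psi(4^{-k})-\psi(s_0)\|_4\lesssim\dd$. H\"older's inequality therefore disposes of the top twenty frequencies, and we leave them out of the sums below.

Put $\mathsf g=\sum_kv_k^*(\psi_k^*+v_k^*)$. We make the bootstrap assumptions
\begin{equation}\label{boot}
\|\mathsf g\|_2\le\eps^{1/2},\qquad\|a\|_{\ell^2}\le\eps^{-1/4}.
\end{equation}
The fixed-time bounds of \S2 show that both quantities are continuous in the interval and that \eqref{boot} holds on short intervals.

\subsection{The coefficients}
Let $s\sim4^{-k}$. Applying \eqref{dia} to $w$ gives
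\[
\|w(s)\|_{4/3}\lesssim2^{-k_0}\dd+\eps^2\sum_{j\ge k}2^{-j}a_j\lesssim\eps^22^{-k}a_k .
\]
Parabolic regularity then yields
\begin{equation}\label{w}
\|\partial^\nu w\|_{4/3}+2^{-3k/2}\|\partial^\nu w\|_{L^{4/3}_tL^\infty_x}\lesssim\eps^22^{(\nu-1)k}a_k,\qquad\|\cM\|_{4/3}\lesssim\eps^22^ka_k .
\end{equation}
Since $|F_{tl}|\le|\psi|(|v|+|w|)$ and $|F_{12}|\le|\psi|^2$, it follows that
\begin{equation}\label{F}
\|F_{tl}\|_\cV+\|\nabla F_{12}\|_2+2^k\|F_{12}\|_2\lesssim\eps^22^k .
\end{equation}

Let $A_\alpha^{(j)}$ be the part of \eqref{A} with $4^{-j}\le s'\le4^{1-j}$. We call it a \emph{block}. Using $\Im(\bar v\psi_t)=|v|^2+\Im(\bar vw)$, split $A_t=A_{t,1}+A_{t,2}$. Then
\begin{equation}\label{blocks}
\begin{gathered}
2^j|A^{(j)}|+|\nabla A^{(j)}|+|A^{(j)}_{t,1}|\lesssim v_j^*(\psi_j^*+v_j^*),\\
\|A^{(j)}_{t,2}\|_{L^1L^\infty}+2^{-j}\|\nabla A^{(j)}_{t,2}\|_{L^1L^\infty}\lesssim\eps^2a_j^2 .
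\end{gathered}
\end{equation}
For $A^{(j)}$ and $\nabla A^{(j)}$ the factor $\psi_j^*$ alone suffices. By \eqref{family}, $\sum_j4^{-j}\|\psi_j^*\|_{L^\infty_x}^2\lesssim1$, so Cauchy--Schwarz gives $|A|^2\lesssim\mathsf g$. Thus
\begin{equation}\label{P}
\cP_s=\partial_t-i\Delta+2A\cdot\nabla+V,\qquad V=\dv A+i(A_t+|A|^2),
\end{equation}
with
\begin{equation}\label{small}
\|V\|_\cV+\|\nabla A\|_2+\|A\|_4^2\lesssim\eps^{1/2},\qquad\|A(s)-A(4^{-k})\|_2\lesssim\eps^{1/2}2^{-k}\quad(s\le4^{-k}).
\end{equation}

\subsection{The linear equation}
Let $c_k=\beta_k+\eps a_k$, so that $\|c\|_{\ell^2}\lesssim1$. The $L^2$ identity for \eqref{schr}, together with \eqref{w} and \eqref{F}, gives $\n_k(v_k)\lesssim c_k$. By Lemma \ref{virial},
\begin{equation}\label{bil0}
\B(v_j^*,Du)\lesssim2^{(j+k)/2}c_j\n_k(u)+2^ja_j\|u\|_4,\qquad j\le k .
\end{equation}
Suppose that $u$ has Fourier support in $|\xi|\sim2^k$, and that the connection is zero or is $A(s)$ with $s\ge4^{-k}$. Since $\|v_j^*Au\|_2\lesssim2^jc_j\eps^{1/4}\|u\|_4$, we obtain
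\begin{equation}\label{bil}
\B(v_j^*,u)\lesssim2^{(j-k)/2}c_j\n_k(u)+2^{j-k}(a_j+\eps^{1/4}c_j)\|u\|_4 .
\end{equation}
Apply this to free waves and sum the squares over the steps of an atom. For $\varphi$ at frequency $2^k$ with $\|\varphi\|_{U^2}\le1$, we get
\begin{equation}\label{bilU}
\B(v_j^*,\varphi)\lesssim2^{(j-k)/2}c_j+2^{j-k}a_j .
\end{equation}
Put $\tilde c_j=c_j+2^{(j-k)/2}$. By \eqref{dom} and \eqref{bilU}, $\B(\psi_j^*,\varphi)\lesssim2^{(j-k)/2}\tilde c_j$. Hence \eqref{blocks} and Cauchy--Schwarz give
\begin{equation}\label{lens}
\iint|A(s)||\nabla u||\varphi|\lesssim\Big(\sum_{4^{-j}\gtrsim s}2^{-j-k}\|v_j^*\nabla u\|_2^2\Big)^{1/2},\qquad s\ge4^{-k}.
\end{equation}

Define
\[
\|u\|_X^2=\sum_k\Big(\|P_ku\|_{V^2}+\sup_{j\le k}\frac{2^{(k-j)/2}}{\beta_j+a_j}\B(v_j^*,P_ku)\Big)^2 .
\]
This norm controls the $V^2$ norm.

\begin{lem}\label{linear}
If $\cP_su=G$, then $\|u\|_X\lesssim\|u(t_0)\|_{L^2}+\|G\|_\cN$.
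\end{lem}

\begin{proof}
First let $u$ have frequency $2^k$, with $s\ge4^{-k}$. The $L^2$ identity and \eqref{F} give
\[
\n_k(u)^2\lesssim\|u(t_0)\|_{L^2}^2+\|G\|_\cN\|u\|_\cS+\eps^2\|u\|_\cS^2 .
\]
By \eqref{bil}, $\|v_j^*\nabla u\|_2\lesssim2^{(j+k)/2}\tilde c_j(\n_k(u)+\eps^{1/4}\|u\|_4)$. So \eqref{P}, \eqref{small} and \eqref{lens} imply
\[
\|u\|_{V^2}\lesssim\|u(t_0)\|_{L^2}+\|G\|_\cN+\n_k(u)+\eps^{1/4}\|u\|_\cS .
\]
For small $\eps$ we absorb the terms in $\|u\|_\cS$. Then \eqref{bil} gives the bilinear part of the norm. Note that the transport term is not small; what closes the estimate is that it is bounded by $\n_k(u)$.

For general $u$, let $s_k=\max(s,4^{-k})$. We claim that
\[
\sum_k\|\cP_{s_k}P_ku-P_k\cP_su\|_\cN^2\lesssim\eps\sum_k\|P_ku\|_\cS^2 .
\]
For the terms containing $V$, use \eqref{small} and $\sum_k\|P_kG\|_\cN^2\lesssim\|G\|_\cN^2$. For the transport terms, \eqref{small} lets us replace $A(s_k)$ by $P_{<k-5}A(s)$. Now use the Littlewood--Paley trichotomy. The commutator and the high--low terms are bounded in $L^{4/3}$ by $\|\nabla A\|_2\sum_{i\le k+5}2^{i-k}\|P_iu\|_4$. In the high--high terms write $A\cdot\nabla u=\dv(Au)-(\dv A)u$. The first part gains $2^{k-i}$. The second has $\ell^2_kL^{4/3}$ norm $\lesssim\sum_{|i-i'|\le3}\|P_i\nabla A\|_2\|P_{i'}u\|_4$. This proves the claim.

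Apply the first part to each $P_ku$, sum the squares, and absorb the error. The sums are finite when $u\in L^\infty_tH^1_x$, and the general case follows by density.
\end{proof}

\subsection{Closing the bootstrap}
Lemma \ref{linear} and \eqref{w} give $2^{-k}\|v(s)\|_X\lesssim\beta_k+\eps^2a_k$ for $s\sim4^{-k}$. Hence $a_k\lesssim\beta_k$, and the first bound in \eqref{ap1} follows.

For the second bound, integrate $\partial_sv=\cL v$ from $4^{-k}$ to $4^{-j}$ and apply $P_{\le j}$. At $s\sim4^{-i}$, the $L^4_x$ bounds on the coefficients give $\|(\cL-\Delta)v\|_{L^4_tL^2_x}\lesssim2^{5i/2}\beta_i$. By Bernstein's inequality,
\[
2^k\|P_{\le j}v_k\|_4\lesssim\sum_{j\le i\le k}\big(2^{2j-i}+2^{(i+j)/2}\big)\beta_i\lesssim2^{(j+k)/2}\beta_k .
\]

Next let $j\le k$, and split $v_{k+1}$ at frequency $2^{(j+k)/2}$. Use H\"older's inequality on the low part and the $X$ bound on the high part. This gives
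\begin{equation}\label{Bjk}
\B(v_j^*,v_k^*)\lesssim2^{-|j-k|/4}\beta_j\beta_k .
\end{equation}
Therefore $\|\mathsf g\|_2^2\lesssim\eps^2\sum_{j,k}\B(v_j^*,v_k^*)\lesssim\eps^2$. Both assumptions in \eqref{boot} have improved.

Finally, integration by parts gives $|\partial_s\int|\psi|^4dx|\lesssim\int|\psi|^2|v|(|v|+|\nabla\psi|)\,dx$. By \eqref{dom},
\[
S(J)^4\lesssim\dd^4+\sum_{j\le k}2^{j-k}\|\psi_k^*v_k^*\|_2\|\psi_k^*v_j^*\|_2 .
\]
Let $\alpha=\sup_k\|v_k\|_4$. By H\"older's inequality and \eqref{Bjk},
\[
\|\psi_k^*v_j^*\|_2\lesssim\beta_j\sum_i\min\big(\alpha,2^{-|i-j|/4}\|\beta\|_{\ell^2}\big)\lesssim\beta_j\big(\alpha\|\beta\|_{\ell^2}\big)^{1/2}.
\]
This proves \eqref{ap2}, and with it Proposition \ref{apriori}. \qed

\section{The two types of bubbles}

Fix $N$ and work on $I_n=\bigcup_{|i|\le N}J_{i,n}$. Constants may now depend on $N$, except in the last step of \S\ref{sec:II}. Applying \S\ref{sec:bounds} on successive unit intervals, we obtain its estimates on $I_n$, with the envelope taken at $t_0=0$.

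Rescale the bubble under study to $k=0$. We may assume that each $\beta_j$ converges as $n\to\infty$. If $K_n\to\infty$ slowly enough, then
\begin{equation}\label{gap}
\lim_{K\to\infty}\limsup_{n\to\infty}\sum_{-2K_n\le j\le-K}\beta_j^2=0 .
\end{equation}
We write $o_K(1)$ for any quantity that vanishes in this double limit. A prime denotes evaluation at heat time $4^{K_n}$. For fixed $s$, put $v=v(s)$ and $A''_\alpha=A_\alpha(s)-A'_\alpha$. By \eqref{schr},
\begin{equation}\label{Pv}
\cP'v=\cM-2A''\cdot Dv-(\dv A''+iA_t''-i|A''|^2)v .
\end{equation}

Call a sequence $u$ \emph{admissible} if $\|u\|_{V^2}\lesssim1$ and $\B(v_j^*,u)\lesssim2^{j/2}\beta_j$ for $j\le0$. By \eqref{dom}, the same bound then holds with $\psi_j^*$ in place of $v_j^*$. By \eqref{bil0}, also $\B(v_j^*,Dv)\lesssim2^{j/2}\beta_j$.

Consider the terms of \eqref{Pv} that are linear in $A''_\alpha$, and integrate their absolute values against an admissible $|u|$. By \eqref{blocks}, the block of index $j\le0$ contributes $O(\beta_j^2+2^{j/2})$. Hence
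\begin{equation}\label{remote}
\text{the blocks with }-K_n<j\le-K\text{ contribute }o_K(1).
\end{equation}

\subsection{Proof of Proposition \ref{typeI}}
Translate a type I frame to the origin. For a Schwartz function $f$, let $Uf$ solve $\cP'Uf=0$ with $Uf(0)=f$. The coefficients of $\cP'$ tend uniformly to those of $\partial_t-i\Delta$. So $Uf-e^{it\Delta}f\to0$ in $L^2_x$ on bounded time intervals.

\textbf{Step 1: the wave $Uf$ does not refocus.} We have
\[
[\cP',D_l']=iF'_{tl}+2F'_{ml}D'_m+\partial_mF'_{ml}.
\]
By \eqref{F} and Lemma \ref{linear}, applied on each unit interval, $\|D'Uf\|_X\lesssim1$. Then \eqref{bil0} shows that $D'Uf$ is admissible. In particular
\[
\|F'_{12}D'Uf\|_{4/3}\le\|\psi'\|_4\|\psi'D'Uf\|_2\lesssim2^{-K_n/2}.
\]
Together with \eqref{F}, this gives
\begin{equation}\label{comm}
\|[\cP',D']Uf\|_\cN\to0,\qquad\|D'Uf-U\nabla f\|_X\to0 .
\end{equation}
Since $[\cP',x+2itD']=2it[\cP',D']$, we also get $\|(x+2itD')Uf(t)\|_{L^2}\lesssim1+o(1)|t|$. The diamagnetic and Gagliardo--Nirenberg inequalities now imply
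\begin{equation}\label{decay}
\|Uf(t)\|_{L^4_x}^2\lesssim\big\|\nabla|Uf(t)|\big\|_{L^2}\lesssim|t|^{-1}+o(1).
\end{equation}

We claim that
\begin{equation}\label{norefocus}
\lim_{T\to\infty}\limsup_{n\to\infty}\|1_{t\ge T}Uf\|_4=0 .
\end{equation}
Otherwise Lemma \ref{inverse} gives $T_n\to\infty$ and frames in which $1_{t\ge T_n}Uf$ has a nonzero weak limit. The $H^1_x$ bound excludes $\lambda_n\to0$ and $|\xi_n|\to\infty$. The bound \eqref{decay} excludes $\lambda_n\sim1$. So $\lambda_n\to\infty$ and $\xi_n\to\xi\in\R^2$.

Approximate $f$ in $L^2$ by $(\partial_1-i\xi_1)\tilde f$, with $\tilde f$ Schwartz. By \eqref{comm}, $Uf$ is then close in $X$ to $(D_1'-i\xi_1)U\tilde f$. The latter tends weakly to zero in these frames, which is a contradiction.

\textbf{Step 2: the outgoing wave persists.} Let $\phi^\infty$ be the profile and $v^\infty$ its field. Let $t_n$ be the right endpoint of $I_n$. Since $v^\infty(s)\in V^2$, the limit $f^\infty(s)$ of $e^{-it\Delta}v^\infty(s,t)$ as $t\uparrow\lim t_n$ exists in $L^2$. By \eqref{ap1}, dominated convergence and conservation of energy,
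\[
\int_0^\infty\|f^\infty(s)\|_{L^2}^2\,ds=E(\phi^\infty).
\]
We claim that
\begin{equation}\label{persist}
\langle v(s,t_n),Uf(t_n)\rangle\to\langle f^\infty(s),f\rangle .
\end{equation}
This is clear if $t_n$ is bounded. Otherwise, by density, take $f=\dv\tilde f$. By \eqref{comm} we may replace $Uf$ by the admissible function $u=D'_lU\tilde f_l$, which satisfies $\cP'u\to0$ in $\cN$.

Apart from the blocks covered by \eqref{remote}, the right side of \eqref{Pv} is bounded in $L^{4/3}$ by a constant $C_K$. Therefore
\[
|\langle v,u\rangle(t_n)-\langle v,u\rangle(T)|\le C_K\|1_{t\ge T}u\|_4+o_K(1).
\]
Let $n\to\infty$, then $T\to\infty$ using \eqref{norefocus}, and then $K\to\infty$. This proves \eqref{persist}.

\textbf{Step 3: orthogonality.} Take finitely many inequivalent frames. In each, approximate $f^\infty$ in $L^2(ds\,dx)$ by a finite sum $\sum\theta_l(s)f_l(x)$, with $\theta_l\in C_c(0,\infty)$ and $f_l$ Schwartz. Consider the waves $\sum\theta_l(s)Uf_l(t_n)$.

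If two frames have incomparable scales, their waves have disjoint supports in $s$ for large $n$. For comparable scales we use the same operator $\cP'$, so the inner product of the waves is constant in time. Evaluate it at the later of the two frame times. It tends to zero by \eqref{decay} if the times separate. Otherwise the centers separate, and it tends to zero by convergence to free waves.

Since $\int_{s_0}^\infty\|v(s,t_n)\|_{L^2}^2\,ds\le E_c+o(1)$, Bessel's inequality and \eqref{persist} prove the proposition. \qed

\subsection{Proof of Proposition \ref{typeII}}\label{sec:II}
Fix a type II class with carrier frequency $\xi$. Put $\kappa=|\xi|^2$ and $\gamma=e^{2\kappa}/(2\kappa)\ge1$. Constants may depend on $\xi$. We take $N$ large enough that $I_n$ contains a bubble of this class.

\textbf{Step 1: isolating the wave.} We choose $\delta_n\to0$ so slowly that, for every fixed $k$, the part of $v_k$ with frequencies in $\delta_n^2/4\le|\,\cdot-\xi|\le4\delta_n^{1/2}$ tends to zero in $L^\infty_tL^2_x$, and hence in $L^4$. This is possible by step approximation. It reduces the question to finitely many sequences of measures $|\hat f_n|^2$, whose weak limits give small mass to small punctured balls about $\xi$.

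We also require that $2^{-K_n/2}\ll\delta_n$, and that $\lambda_n^{-1}+|\xi_n-\xi|\ll\delta_n$ for each bubble of the class in $I_n$. Let $\Pi$ be a smooth projection to the ball of radius $\delta_n$ about $\xi$, and let $\Psi=\Pi v(1)$. Then $\|\Psi\|_4\ge\eta-o(1)$ on each interval whose bubble is in the class.

Let $\mathcal U$ be the set of admissible functions, with a fixed large constant, whose Fourier support lies within $10\delta_n$ of $\xi$. It is translation invariant, and its elements are $O(\delta_n)$ in $L^\infty$. It contains $\Psi$ and $\nabla\Psi$, by the $X$ bound. By \eqref{bilU}, it contains the unit ball of $U^2$ with this Fourier support.

We call $f$ \emph{null} if $\sup_{u\in\mathcal U}\B(f,u)\to0$. We call $G$ \emph{negligible} if $\sup_{u\in\mathcal U}\iint|G||u|\to0$. Both properties survive convolution with kernels bounded in $L^1$. We use the following facts.
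\begin{itemize}
\item Sequences bounded in $L^2_{t,x}$ are null, and sequences bounded in $L^1_{t,x}$ are negligible.
\item Sequences bounded in $V^2$, with frequencies at distance $\gtrsim\delta_n^{1/2}$ from $\xi$, are null. This follows from Bourgain's bilinear estimate \cite{Bo}, Galilean invariance and step approximation.
\item A product of three factors bounded in $L^4$ is negligible if one factor is null.
\item The fields $A(s)$ and $A'$ are null. Indeed each block is bounded in $L^2$, and the blocks with $j\le-K$ have total bilinear norm $O(2^{-K/2})$.
\end{itemize}

\textbf{Step 2: the limiting equation.} On compact ranges of $s$, the term $(\cL-\Delta)v$ and its derivatives are bounded in $L^2_{t,x}$. So, modulo null terms, $v$ evolves by the linear heat flow, and only its frequencies within $\delta_n^2$ of $\xi$ matter. Also $\B(\psi(4^K),u)\lesssim2^{-K/2}$ for $u\in\mathcal U$. Integrating $\partial_s\psi=Dv$, we find that for each fixed $s$, modulo null terms,
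\begin{equation}\label{plane}
v(s)\equiv e^{(1-s)\kappa}\Psi,\qquad\psi_l(s)\equiv-i\xi_l\kappa^{-1}e^{(1-s)\kappa}\Psi .
\end{equation}
Spatial derivatives act on these relations as multiplication by $i\xi$.

We now evaluate \eqref{Pv} at $s=1$, modulo negligible terms. By \eqref{remote}, it suffices to insert \eqref{plane} on compact ranges of heat time and then let the ranges grow.

The two cubic terms in $\cM$ cancel. The terms containing $\dv A''$, $A''_{t,2}$, or two factors of the connection are negligible. From \eqref{A},
\[
2A''\cdot Dv\equiv-\frac{i\mu}\kappa|\Psi|^2\Psi,\qquad iA''_tv\equiv\frac{i\mu}{2\kappa}|\Psi|^2\Psi .
\]
In the equation for $w$, the term $(\cL-\Delta)w$ is bounded in $L^1_{t,x}$ on compact ranges of $s$. Also $\|w(4^{-K})\|_{4/3}\lesssim2^{-K}$. Duhamel's formula therefore gives
\[
\cL w\equiv-\kappa\int_0^1e^{-(1-s)\kappa}\,i\mu\big(-\kappa^{-1}e^{3(1-s)\kappa}\big)\,ds\;|\Psi|^2\Psi=i\mu\frac{e^{2\kappa}-1}{2\kappa}|\Psi|^2\Psi .
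\]
Adding these contributions, we get $\cP'v\equiv i\mu\gamma|\Psi|^2\Psi$.

Now apply $\Pi$. By the choice of $\delta_n$, it changes $|\Psi|^2\Psi$ by $o(1)$ in $L^{4/3}$. By \eqref{blocks}, the potentials $\dv A'$, $A'_{t,1}$ and $|A'|^2$ produce negligible terms. The commutators of $\Pi$ with $A'\cdot\nabla$ and with $A'_{t,2}$ contribute $O(\delta_n^{-1}2^{-K_n/2})$. Thus
\begin{equation}\label{envelope}
\cP'\Psi=i\mu\gamma|\Psi|^2\Psi+G,\qquad G\text{ negligible}.
\end{equation}

\textbf{Step 3: mass.} By \eqref{envelope}, $\|\Psi(t)\|_{L^2}$ is constant on $I_n$ up to $o(1)$. On an interval containing a bubble of the class, $\|\Psi\|_4^2\lesssim\|\Psi\|_{V^2}\|\Psi\|_{L^\infty L^2}$. Hence $\|\Psi(t)\|_{L^2}^2\gtrsim\eta^4$ throughout $I_n$, with a constant depending only on $E_0$.

At a fixed time, $(\cL-\Delta)v$ is bounded in $L^{3/2}_x$, so its projection by $\Pi$ tends to zero in $L^2_x$. Thus $\Pi v(s)-e^{(1-s)\kappa}\Psi\to0$ in $L^\infty_tL^2_x$ for each $s$, and
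\[
\int_{4^{-K}}^{4^K}\|\Pi v(s,t)\|_{L^2}^2\,ds=\gamma\|\Psi(t)\|_{L^2}^2+o_K(1).
\]
This proves the second part of the proposition. It also has two further consequences. First, $\gamma\|\Psi\|_{L^2}^2\le E_c+o(1)$. Second, the family at the lower level $20-K_n$ has energy at most $E_c-\eta'+o(1)$, for some $\eta'\gtrsim\eta^4$.

\textbf{Step 4: a bound independent of $N$.} By \eqref{ap1} and \eqref{gap}, the defect at this lower level tends to zero. Its size on $I_n$ is therefore at most $L(E_c-\eta')+1<\infty$ for large $n$. Split $I_n$ into intervals on which this size is at most $\eps$. Their number is bounded independently of $N$.

On one such interval, apply \S\ref{sec:bounds} to the lower level, and let $\beta'$ be its envelope. From here on, implicit constants do not depend on $N$.

Absorb the real potential $-\mu\gamma|\Psi|^2$ into $A'_t$. This adds $\gamma\iint|\nabla|\Psi|^2|\,|\Psi|^2\le C_N\delta_n$ to $\n_0(\Psi)^2$. The terms of $\n_0(\Psi)^2$ that involve $G$ or $F'$ also tend to zero, by negligibility, \eqref{F} and admissibility. Hence $\n_0(\Psi)\lesssim1$, and \eqref{bil0} gives
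\[
\sum_{j\le-K_n}2^{-j}\|v_j^*\nabla\Psi\|_2^2\lesssim\|\beta'\|_{\ell^2}^2+C_N2^{-K_n}\lesssim1 .
\]
By \eqref{blocks}, we also have $\|A'_{t,2}\|_{L^1L^\infty}\lesssim1$.

Both of these quantities are additive over time intervals. We may therefore subdivide $O(1)$ more times to make them as small as we wish. The function $(\partial_t-i\Delta)\Psi-i\mu\gamma|\Psi|^2\Psi$ has frequencies within $O(\delta_n)$ of $\xi$. By \eqref{lens} and \eqref{envelope}, it is small in the dual of $U^2$ on each piece.

Theorem \ref{NLS} now applies to $\gamma^{1/2}\Psi$, whose mass is at most $E_c+o(1)<E_*$. We conclude that $\limsup_n\|\Psi\|_{L^4(I_n\times\R^2)}$ is bounded independently of $N$. Each bubble of the class contributes $\eta^4$ to the fourth power of this norm, so there are only finitely many. \qed

\section{Closing the argument}

\subsection{Small oscillation}

\begin{proof}[Proof of Theorem \ref{thmA}]
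Take $E_0=E$. In view of Theorem \ref{tech}, it suffices to show that the hypothesis places $\phi$ in the dispersed class, with $\delta\to0$ as $\eps_0\to0$. By \eqref{dia} and \eqref{dom}, we only need $s^{1/2}\|\psi(s)\|_\infty$ to be small for $s\le|I|$.

On $\H^2$, the function $d(\phi,Q)$ is subcaloric. Chaining discs of radius $s^{1/2}$ shows that $\phi(s)$ varies by $O(\eps_0)$ on each such disc. Interpolating with the bound on second derivatives gives $s^{1/2}|\psi|\lesssim\eps_0^{1/2}$.

On $\Sp^2$, use $\partial_s\phi=\Delta\phi+|\nabla\phi|^2\phi$. Chaining gives $s^{1/2}\|\nabla e^{s\Delta}\phi\|_\infty\lesssim\eps_0$. Split the Duhamel integral at $\eps_0s$, and use the energy bound on the first part. Then $q(s)=\sup_{s'\le s}s'^{1/2}\|\psi(s')\|_\infty$ satisfies $q\lesssim\eps_0+q^2|\log\eps_0|$. Since $q(0)=0$, continuity gives $q\lesssim\eps_0$.
\end{proof}

\begin{lem}\label{continue}
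A smooth solution on $[0,T)$, $T<\infty$, with energy below $E_*$ and $\nabla\phi\in L^4([0,T)\times\R^2)$ extends past $T$.
\end{lem}

\begin{proof}
Apply Proposition \ref{apriori} on finitely many intervals, and let $k_0\to\infty$. For smooth data, $\beta_k\lesssim\min(1,2^{-k/10})$. Take an admissible pair $(q,r)$ with $20<r<\infty$. By \eqref{dom},
\[
\|\nabla\phi\|_{L^q_tL^\infty_x}\lesssim\sum_k2^{2k/r}\beta_k<\infty .
\]
Now use Theorem \ref{local}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corB}]
For (a), apply Theorem \ref{thmA} on compact subintervals of a short interval ending at $T$, and then apply Lemma \ref{continue}.

For (b), let $\xi=\mathsf P/\mathsf M$. Completing the square gives, at every time,
\[
E(\phi)-\frac{|\mathsf P|^2}{\mathsf M}=\int\tfrac12|\nabla r|^2+\tfrac12\big|\sinh r\,\nabla\theta-2\tanh\tfrac r2\,\xi\big|^2+2|\xi|^2\tanh^2\tfrac r2\,\sinh^2\tfrac r2\ dx .
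\]
Let $B$ be a disc of radius $\ell$. If $\ell|\xi|\le\sigma^{1/4}$, the first two terms show that the energy in $B$ is $O(\sigma^{1/2})$. Otherwise the last term shows that the mean of $r^4$ over $B$ is $O(\sigma^{1/2})$. In both cases $\osc(\phi(t),B)\lesssim\sigma^{1/8}$. Theorem \ref{thmA} and Lemma \ref{continue} finish the proof.
\end{proof}

\subsection{The minimal solution}
Let $M=\H^2$. Suppose that $L(E_0)=\infty$ in the full class, or in the symmetric class with $E_0<m\cE$. Theorem \ref{tech} gives an exact solution $\phi$ of energy $E_c$, on an open interval, with infinite size in both time directions. We identify it with its trace, and define $\lambda(t)$ by
\[
\|\nabla\phi\|_{L^4([t,t+\lambda(t)^2]\times\R^2)}=\eps .
\]

For any sequence of times $t_n$, Theorem \ref{tech} applies to the translates $\phi(t_n+\cdot)$, taken at sufficiently high levels. The scale it produces is comparable to $\lambda(t_n)$. The traces converge in $L^2_{loc}$, and the limit has the same energy. So there is a function $x(t)$ for which the precompactness in Theorem \ref{thmC}(b) holds. In the symmetric class we may take $x(t)=0$. In particular,
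\begin{equation}\label{tight}
\lim_{R\to\infty}\ \sup_t\int_{|x-x(t)|\ge R\lambda(t)}|\nabla\phi|^2\,dx=0 .
\end{equation}

\begin{lem}\label{nocollapse}
The solution $\phi$ is global. There are intervals $J_n$ with $\sup_{J_n}\lambda=o(|J_n|^{1/2})$.
\end{lem}

\begin{proof}
We claim that for each $C$ there is $c>0$ such that $|t'-t|\le C\lambda(t)^2$ implies $\lambda(t')\ge c\lambda(t)$. Normalize $\lambda(t)=1$ and $x(t)=0$. Let $\zeta$ be a radially decreasing cutoff to the disc of radius $R$, and put
\[
\mathsf m(t')=\min_Q\int\zeta^2\big(\cosh d(\phi(t'),Q)-1\big)\,dx .
\]
The minimizing $Q$ is the normalization of the vector $\int\zeta^2\phi\,dx$. Let $r=d(\phi,Q)$. The Moser--Trudinger inequality shows that $Q$ is within a bounded distance of the mean position of $\phi$ on the disc, and that $\int\zeta^2e^{3r}\lesssim R^2$. By \eqref{SM} and Cauchy--Schwarz,
\[
|\partial_t\mathsf m|\lesssim R^{-1}\|\zeta\sinh r\|_{L^2}\lesssim R^{-1/2}\mathsf m^{1/4}.
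\]
So $\mathsf m^{3/4}$ changes by $O(CR^{-1/2})$ between $t$ and $t'$. By compactness, $\mathsf m(t)\gtrsim1$ for all large $R$. Fixing $R$ large, we get $\mathsf m(t')\gtrsim1$.

On the other hand, suppose $\lambda(t')\to0$. By \eqref{tight}, $\nabla\phi(t')\to0$ in $L^1$ of the disc. The Poincar\'e and Moser--Trudinger inequalities then give $\mathsf m(t')\to0$. This proves the claim.

Near a finite right endpoint of the lifespan we would have $\lambda\to0$, contrary to the claim. The same holds at a finite left endpoint, along consecutive unit intervals. So $\phi$ is global.

Finally, suppose that $|J|\le C\sup_J\lambda^2$ for every interval $J$. The claim shows that $\lambda$ is essentially constant on each $J$. Then $J$ contains a bounded number of unit intervals, which is false for long $J$.
\end{proof}

\begin{lem}\label{travel}
If $\sup_{J_n}\lambda=o(|J_n|^{1/2})$, then $|J_n|^{-1/2}\operatorname{diam}x(J_n)\to\infty$.
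\end{lem}

\begin{proof}
Suppose not. After rescaling and translating, $|J_n|=1$, $\sup_{J_n}\lambda\to0$, and $|x(t)|\le C$ on $J_n$.

Use half-plane coordinates $(X,Y)$ on $\H^2$, and put $h=-\log Y$ and $b=e^h\nabla X$. In the frame $(Y\partial_X,Y\partial_Y)$ we have $\psi=b-i\nabla h$ and $A=b$. Equation \eqref{SM} reads
\begin{equation}\label{hX}
\partial_te^h=-\dv(e^hb),\qquad\partial_t(Xe^h)=\Delta h-\dv(Xe^hb).
\end{equation}
Using $\partial_1b_2-\partial_2b_1=\partial_1h\,b_2-\partial_2h\,b_1$, one computes the conservation law
\begin{equation}\label{mom}
\partial_tb_l+\partial_m(b_lb_m+\partial_lh\,\partial_mh)+\tfrac12\partial_l(|b|^2-|\nabla h|^2)=\partial_l\Delta h .
\end{equation}
For an exact solution, we derive \eqref{mom} at heat time $s$. The additional terms are $\partial_l\Re\,w+O(|\psi||w|)$, and they vanish in the limit $s\to0$.

The stress tensor in \eqref{mom} has trace $2|b|^2$. Let $\chi$ be a cutoff equal to $1$ on $|x|\le C+1$. Then
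\[
\frac d{dt}\int\chi\,x\cdot b\,dx=2\int\chi|b|^2dx+O\Big(\int_{\operatorname{supp}\nabla\chi}|\nabla\phi|^2+|\nabla\phi|\,dx\Big).
\]
By \eqref{tight}, both the functional and the error tend to zero uniformly on $J_n$. So does $\int(1-\chi)|b|^2dx$. Hence $\int_{J_n}\int|b|^2\to0$.

Up to a set of vanishing length, $J_n$ is tiled by intervals $[t,t+\lambda(t)^2]$. On one of them, the time average of $\int|b|^2dx$ tends to zero. Rescale that interval to $[0,1]$ and apply Theorem \ref{tech}. We may normalize by isometries $(X,Y)\mapsto(pX+q,pY)$, which act transitively and preserve $b$. The limit is a weak solution of energy $E_c$ with $b=0$ on $[0,1]$.

By \eqref{hX}, $h$ is independent of $t$, $X$ depends only on $t$, and $\Delta h=\varpi e^h$ for a constant $\varpi$. Test this equation with logarithmic cutoffs $\chi_R$. Since $\nabla h\in L^2$,
\[
|\varpi|\int\chi_Re^h\,dx\le\|\nabla h\|_{L^2}\|\nabla\chi_R\|_{L^2}\to0 .
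\]
So $\varpi=0$. Then $h$ is harmonic with gradient in $L^2$, and hence constant. This contradicts $E_c>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
For $m=1$, the bound in (a) is the definition of $\cE$. Let $m\ge2$ and $E_0=E<m\cE$. If $L(E_0)$ were infinite in the symmetric class, we would obtain a minimal solution with $x(t)=0$. This contradicts Lemmas \ref{nocollapse} and \ref{travel}. So the bound holds on every compact subinterval of the lifespan, and Lemma \ref{continue} gives global existence.

For (b), take $E_0>\cE$ and work in the full class. We have $L(E)=\infty$ for $\cE<E\le E_0$, so $E_c\le\cE$. The minimal solution is exact, with energy $E_c$ and infinite size, so $\cE\le E_c$. Lemmas \ref{nocollapse} and \ref{travel} give its remaining properties.
\end{proof}

\end{document}
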